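\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[text={15cm,24cm},top=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[The counting function for generic metrics]{The counting function of the Laplace operator for generic metrics and a converse to B\'erard's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension $d\geq2$. We prove that a Baire generic smooth metric with an elliptic closed geodesic admits no power saving in the remainder of Weyl's law or of its Riesz means. The conjectured generic power saving is therefore false on every such manifold. For $d=2$ any prescribed improvement of the bound $o(\lambda)$, however weak, fails generically among these metrics. It follows that B\'erard's logarithmic estimate holds throughout a $C^2$-open set of metrics on a closed orientable surface if and only if none of them has conjugate points. The main step for surfaces is to create an open set of closed geodesics by a $C^\infty$-small change of the metric.
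\end{abstract}

\maketitle

Throughout, $M$ is a closed connected manifold of dimension $d=n+1\geq2$. A smooth Riemannian metric $g$ determines the non-negative Laplace operator $\Delta$, and we fix an orthonormal basis of $L^2(M)$ with $\Delta\varphi_j=\lambda_j^2\varphi_j$, $\lambda_j\geq0$. The counting function and its Riesz means are
$$
N(\lambda)=\#\{j:\lambda_j<\lambda\},\qquad R_kN(\lambda)=\sum_{\lambda_j<\lambda}(1-\lambda_j/\lambda)^k .
$$
Let $\sum_iA_i\lambda^{d-i}$ be the asymptotic expansion of the mollified counting function \cite{DG}. For $0\leq k<d$ we study the remainder
$$
E_k(\lambda)=R_kN(\lambda)-\sum_{i=0}^{k+1}\frac{k!\,(d-i)!}{(d-i+k)!}\,A_i\lambda^{d-i}.
$$
In particular $E_0$ is the remainder in Weyl's law.

For every metric $E_k(\lambda)=O(\lambda^{d-1-k})$, see H\"ormander \cite{Hor}. If the periodic geodesics form a null set, then $O$ can be replaced by $o$. This is due to Duistermaat and Guillemin \cite{DG} for $k=0$ and to Safarov \cite{Saf} for $k>0$, and by the bumpy metric theorem \cite{An} it applies to a generic metric. A rate is available under geometric assumptions. On surfaces without conjugate points and on manifolds of non-positive curvature,
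\begin{equation}\label{log}
E_k(\lambda)=O\left(\frac{\lambda^{d-1-k}}{(\log\lambda)^{k+1}}\right).
\end{equation}
The case $k=0$ is B\'erard's theorem \cite{Ber}, which Bonthonneau \cite{Bon} extended to all manifolds without conjugate points. The case $k>0$ was proved by Mroz and Strohmaier \cite{MS}.

One would like to know whether the geometric assumption in (\ref{log}) is really needed, and what holds for a generic metric. Canzani and Galkowski \cite[\S1.4]{CG1} record the belief of many experts that a Baire generic metric satisfies
\begin{equation}\label{conj}
E_0(\lambda)=O(\lambda^{d-1-\delta})\quad\text{for some }\delta>0 .
\end{equation}
In \cite{CG2} they obtained a gain of a power of $\log\lambda$ for a predominant set of finitely smooth metrics, predominance being an analogue of full measure. They also gave heuristic reasons to doubt that such bounds are Baire generic. The lower bounds of \cite{JPT}, logarithmic on negatively curved surfaces and of order $\lambda^{d-2}$ in higher dimensions, are compatible with (\ref{conj}).

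We call a closed geodesic \emph{elliptic} if the eigenvalues of its linearised Poincar\'e map are simple and have modulus one. Let $\E$ be the set of smooth metrics on $M$ that have such a geodesic, with the $C^\infty$ topology. It is an open set of metrics. It is never empty, because on an embedded copy of $S^1\times B^n$ one can prescribe the metric $(1-\sum a_i^2y_i^2)\,\dd t^2+\dd y^2$ with small generic $a_i$. Our main results are the following two theorems.

\begin{thm}\label{surf}
Let $d=2$, and let $\omega$ be any positive function with $\omega(\lambda)\to0$ as $\lambda\to\infty$. Then for every $g$ in a residual subset of $\E$
$$
\limsup_{\lambda\to\infty}\frac{|E_k(\lambda)|}{\lambda^{1-k}\,\omega(\lambda)}=\infty,\qquad k=0,1 .
$$
\end{thm}

\begin{thm}\label{all}
Let $d\geq2$. Then for every $g$ in a residual subset of $\E$
$$
\limsup_{\lambda\to\infty}\frac{|E_k(\lambda)|}{\lambda^{d-1-k-\delta}}=\infty\qquad\text{for all }\delta>0\text{ and }0\leq k<d .
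$$
\end{thm}

Thus there is no closed manifold of dimension at least two on which (\ref{conj}) is Baire generic. On surfaces the theorems of Duistermaat--Guillemin and Safarov are the best possible generic statements, and (\ref{log}) has the following converse.

\begin{cor}\label{converse}
Let $M$ be an orientable surface, let $k\in\{0,1\}$, and let $\U$ be a set of smooth metrics that is open in the $C^2$ topology. The following are equivalent.
\begin{itemize}
\item[(i)] No metric in $\U$ has conjugate points.
\item[(ii)] Every metric in $\U$ satisfies (\ref{log}).
\item[(iii)] There is a function $\omega(\lambda)\to0$ such that every metric in $\U$ satisfies $E_k(\lambda)=O(\lambda^{1-k}\omega(\lambda))$, with a constant that may depend on the metric.
\end{itemize}
\end{cor}

The construction behind Theorem \ref{surf} also has dynamical consequences. The first uses a theorem of Berger and Turaev \cite{BT}. The second confirms, for surfaces, an expectation stated in \cite{CG2}.

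\begin{cor}\label{dyn}
Let $d=2$.
\begin{itemize}
\item[(a)] The metrics whose geodesic flow has positive Liouville entropy are dense in $\E$. In particular, some positively curved metrics on $S^2$ have this property.
\item[(b)] Given any function $a(T)$, a generic $g\in\E$ has more than $a(T)$ prime closed geodesics of length less than $T$, for arbitrarily large values of $T$.
\end{itemize}
\end{cor}

The closest earlier results concern maps. Open sets of periodic points were produced for area-preserving maps by Gonchenko, Turaev and Shilnikov \cite{GTS} and, near elliptic points, by Gelfreich and Turaev \cite{GT}. Callis \cite{Cal} constructed billiard orbits that are periodic to high order. Combining such degeneracies with Baire's theorem is an idea of Kaloshin \cite{Kal}, and Asaoka \cite{As} obtained them from invariant circles. The difficulty here is that a change of metric does not act locally in phase space, so that these perturbations are not directly available. For Finsler metrics they are, by work of Burago and Ivanov \cite{BI}. We glue fields of geodesics in the manner of Gluck and Singer \cite{GS}. We also apply the Nash--Moser theorem to a Radon transform, as Guillemin \cite{Gui} and Ambrozio, Marques and Neves \cite{AMN} did for Zoll problems on spheres. That many periodic geodesics force eigenvalues to cluster is classical \cite{DG,SV}.

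We do not know whether Theorem \ref{surf} holds for $d\geq3$. There the Radon transform sends functions of $d$ variables to functions of $2d-2$ variables and is not onto. Our results do not decide whether (\ref{log}) is optimal in negative curvature.

\section{Proofs and main constructions}

Let $\Phi_t$ be the Hamiltonian flow of $|\xi|_g$. Suppose that a hypersurface $\Sigma$ is transverse to a closed geodesic. By restriction, the nearby unit covectors over $\Sigma$ form an open subset of $T^*\Sigma$. The Poincar\'e map $F$ is symplectic. For $F$ and for each of its iterates, the return time $\tau$ satisfies $\dd\tau=F^*\sigma-\sigma$, where $\sigma$ is the tautological one-form.

We say that $g$ has a \emph{flat orbit of order $m$} if, for some $T>0$, $\Phi_T$ differs from the identity near some unit covector by $O(\mathrm{dist}^m)$. We say that $g$ has a \emph{periodic island} if $\Phi_T$ is the identity on a non-empty open set. By the formula for $\dd\tau$, the first property holds if an iterate of $F$ is $\Id+O(|z|^m)$ at the fixed point, and the second holds if an iterate of $F$ is the identity on an open set. A function $f$ \emph{generates} the map $(x,\xi)\mapsto(x',\xi')$ if
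$$
x'-x=\partial_2f(x,\xi'),\qquad \xi-\xi'=\partial_1f(x,\xi').
$$
Finally, put
$$
Z(\mu)=\#\{j:|\lambda_j-\mu|<\mu^{-1/4}\}.
$$
All the results will be deduced from three propositions.

\begin{prop}\label{flat}
For every $m$, the metrics with a flat orbit of order $m$ are dense in $\E$.
\end{prop}

\begin{prop}\label{island}
Let $d=2$ and let $\U\subset\E$ be open and non-empty. There are a closed disc $D\subset\R^2$, an integer $p$ and a number $T_0$ with the following property. For every $f$ in a neighbourhood of zero in $C^\infty(D)$, some metric in $\U$ has a local cross section whose $p$-th return map is generated by $f$ in suitable area coordinates, with return time less than $T_0$. In particular, taking $f=0$, some metric in $\U$ has a periodic island.
\end{prop}

\begin{prop}\label{cluster}
If $g$ has a flat orbit of order $m\geq8$, there is $c>0$ such that $Z(\mu)\geq c\mu^{d-1-4d/m}$ for arbitrarily large $\mu$. If $g$ has a periodic island, there is $c>0$ such that $Z(\mu)\geq c\mu^{d-1}$ for arbitrarily large $\mu$.
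\end{prop}

We first take these for granted and derive the theorems. Clusters are converted into lower bounds by the next lemma.

\begin{lem}\label{taub}
For fixed $g$ and $k$ there are $c,C>0$ such that, if $C\mu^{-1/4}\leq\kappa\leq1$ and $Z(\mu)\geq\kappa\mu^{d-1}$, then
$$
\sup_{|\lambda-\mu|\leq1}\lambda^k|E_k(\lambda)|\geq c\,\kappa^{k+1}\mu^{d-1}.
$$
\end{lem}

\begin{proof}
On $\lambda>0$, the $(k+1)$-st derivative of $\lambda^kE_k(\lambda)$ is $k!\sum_j\delta_{\lambda_j}-Q$, where $Q$ is a polynomial of degree at most $d-1$. Pair it with $\psi((\lambda-\mu)/\eta)$, where $\psi\in C_0^\infty(-1,1)$ is non-negative and equals one on $[-\frac12,\frac12]$, and $\eta=c_1\kappa$. If $c_1\leq1$ is small, $Q$ contributes at most $\frac12\kappa\mu^{d-1}$. If $C\geq2/c_1$, the eigenvalues contribute at least $\kappa\mu^{d-1}$. After $k+1$ integrations by parts, the pairing is bounded by a constant times $\eta^{-k}\sup_{|\lambda-\mu|\leq1}\lambda^k|E_k(\lambda)|$.
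\end{proof}

\noindent{\bf Proof of Theorems \ref{surf} and \ref{all}:}\\
The eigenvalues depend continuously on $g$, so a lower bound for $Z(\mu)$ at a fixed $\mu$ is an open condition. By Propositions \ref{flat} and \ref{cluster}, each of the open sets
$$
\{g\in\E: Z(\mu)\geq\mu^{d-1-1/J}\text{ for some }\mu>J\},\qquad J=8,9,\dots,
$$
is dense. For $g$ in their intersection, Lemma \ref{taub} with $\kappa=\mu^{-1/J}$ and $J\to\infty$ gives Theorem \ref{all}.

In Theorem \ref{surf} we may enlarge $\omega$, so we assume that it is decreasing and that $\omega(\lambda)\geq\lambda^{-1/8}$. Put $\kappa(\mu)=\omega(\mu-1)^{1/3}$. By Propositions \ref{island} and \ref{cluster}, the open sets
$$
\{g\in\E: Z(\mu)\geq\kappa(\mu)\mu\text{ for some }\mu>J\}
$$
are dense. For $g$ in their intersection, Lemma \ref{taub} provides arbitrarily large $\mu$ and points $\lambda\in[\mu-1,\mu+1]$ with $\lambda^k|E_k(\lambda)|\geq c\kappa(\mu)^2\mu$. Since $\omega(\lambda)\leq\kappa(\mu)^3$, the theorem follows.\qed\\

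\noindent{\bf Proof of Corollary \ref{converse}:}\\
By \cite{Ber,MS}, (i) implies (ii), and (ii) obviously implies (iii). If (iii) holds, then $\U\cap\E$ is empty by Theorem \ref{surf}. Contreras and Mazzucchelli \cite{CM} proved that the smooth metrics on $M$ that have an elliptic closed geodesic or an Anosov geodesic flow are $C^2$-dense. Hence Anosov metrics are $C^2$-dense in $\U$. They have no conjugate points \cite{Kl}, and having conjugate points is a $C^2$-open condition. This proves (i).\qed\\

\noindent{\bf Proof of Corollary \ref{dyn}:}\\
By \cite{BT}, the identity of a closed disc is a $C^\infty$-limit of area-preserving diffeomorphisms of positive metric entropy. Take such a map on a disc in the interior of $D$. Its generating function is $C^\infty$-small and extends to a small function on $D$, so Proposition \ref{island} realises the map as a return map. The flow then has a positive Lyapunov exponent on a set of positive measure, and Pesin's formula gives (a). The last assertion of (a) holds because $\E$ contains ellipsoids.

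For (b) take $f=\delta\sin(jx)\sin(j\xi)$, with $j$ large and then $\delta$ small. Its critical points give as many non-degenerate closed geodesics of length less than $T_0$ as we wish. These persist under perturbation. So for each $J$ the inequality in (b) holds with some $T>J$ on an open dense subset of $\E$.\qed\\

We turn to the propositions. The first step is to close up an $n$-parameter family of geodesics.

\begin{lem}\label{tube}
Every $g\in\E$ is a $C^\infty$-limit of metrics with the following property. There are a prime closed geodesic $\gamma$ and a chart $(t,y)$, $|t|<2\ell$, $|y|<\ell$, in which the metric has the form
$$
\dd t^2+h_{ij}(t,y)\,\dd y^i\dd y^j .
$$
The geodesic $\gamma$ meets the chart only in the line $y=0$, once per period. Its Poincar\'e map $F(y,\eta)$ on $\{t=0\}$ satisfies $F(y,0)=(y,0)$ for all small $y$.
\end{lem}

\begin{proof}
Fix $l$. We construct a perturbation that is arbitrarily small in $C^l$. Let $K$ be a large integer, depending only on $l$ and $d$.

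The theorem of Klingenberg and Takens \cite{KT,An} states that, for any open, dense and conjugation invariant set of symplectic jets of a given order, the Poincar\'e maps of all prime closed geodesics of a $C^\infty$-generic metric have their jets in this set. We may therefore assume that $g$ has a prime elliptic closed geodesic $\gamma_0$ with non-degenerate twist and with no resonances of order at most $K$. Choose Fermi coordinates $(t,x)$ on a box about a short arc of $\gamma_0$, such that the box contains no other points of $\gamma_0$. By Birkhoff's normal form \cite[Appendix 7]{Ar}, there are symplectic coordinates $z\in\C^n$ on the section $t=0$ in which the Poincar\'e map is
$$
P(z)=P_0(z)+O(|z|^K),\qquad P_0(z)=\big(e^{2\pi i\alpha_j(J)}z_j\big)_{j=1}^n,\qquad J_j=|z_j|^2 .
$$
Here $\alpha$ is a polynomial map, $\dd\alpha(0)$ is invertible, and $\alpha_1(0)\notin\Z$. In the box, the geodesic through $z$ is a graph $x=X(t,z)$.

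Let $q$ be a large prime and $r=q^{-1/3}$. Constants will not depend on $q$. We call a function \emph{negligible} if its $C^{l+2}$ norm is $O(q^{C-K/3})$ with an exponent $C$ that depends only on $l$ and $d$. There is a point $J^*=r^2(1,\dots,1)+O(q^{-1})$ with $q\alpha(J^*)\in\Z^n$. Put $z(\theta)=((J_j^*)^{1/2}e^{i\theta_j})_j$. This is a Lagrangian torus on which $P_0^q=\Id$. Since $q$ is prime and $\alpha_1(J^*)\notin\Z$,
\begin{equation}\label{sep}
|P_0^jz(\theta)-z(\theta)|\geq cr/q,\qquad 0<j<q .
\end{equation}

For $|j|\leq q$, the map $P_0^j$ preserves $|z|$ and its derivatives of order $s$ are $O(q^s)$. Hence the maps $S_j=P_0^{-j}\circ(P_0^{-1}P)\circ P_0^j$ differ negligibly from the identity on $|z|\leq3dr$. A composition of at most $q$ such maps has the same property on $|z|\leq2dr$. As $P_0^{-j}P^j=S_{j-1}\circ\dots\circ S_0$, we conclude that
\begin{equation}\label{iter}
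P^j-P_0^j\ \text{ is negligible on }|z|\leq2dr,\qquad 0\leq j\leq q .
\end{equation}

The kernel of $\dd_zX(0,0)$ is a Lagrangian subspace, so it is transverse to one of the $2^n$ coordinate Lagrangian subspaces \cite[\S41]{Ar}. Thus there are $\theta^0\in\{0,\pi/2\}^n$ and $\ell_1>0$ such that $r^{-1}\partial_\theta X(t,z(\theta))$ has a uniformly bounded inverse for $|t|\leq\ell_1$ and $|\theta-\theta^0|\leq\ell_1$.

Next we find a place where the geodesic through $z^0=z(\theta^0)$ is far from its later passages. For $0<j<q$ let
$$
\delta_j=|P^jz^0-z^0|,\qquad D_j(t)=X(t,P^jz^0)-X(t,z^0).
$$
By (\ref{sep}) and (\ref{iter}), $\delta_j\geq cr/q$. The geodesic equation gives $|D_j|+|\dot D_j|\geq c\delta_j$ and $|\ddot D_j|\leq C\delta_j$. For small $\epsilon$ it follows that $|D_j|\leq\epsilon\delta_j$ only on a set of $t$ of measure $O(\epsilon)$. Taking $\epsilon=c/q$, we find $t_*\in[\ell_1/3,2\ell_1/3]$ with $|D_j(t_*)|\geq crq^{-2}$ for all $0<j<q$. Put
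$$
s=q^{-3},\qquad x_*=X(t_*,z^0),\qquad \mathcal B=\{|t-t_*|<s,\ |x-x_*|<s\}.
$$
After leaving $\mathcal B$, the geodesic through $z^0$ stays away from $\overline{\mathcal B}$ until it has made $q$ turns. The same is true for $z(\theta)$ with $\theta$ close to $\theta^0$.

The box $\mathcal B$ is foliated by the outgoing geodesics $x=X(t,z(\theta))$, and also by the returning geodesics $x=X(t,P^qz(\theta))$. Let $\Theta$ and $\Theta'$ be the functions on $\mathcal B$ that give the label $\theta$ in the two foliations. Both families are Lagrangian. Their unit tangent fields are therefore gradients of functions $\phi$ and $\phi'$, which we take to vanish at the centre of $\mathcal B$. The chart $(\phi,\Theta)$ and its inverse have derivatives bounded by powers of $q$. By (\ref{iter}), $(\phi',\Theta')-(\phi,\Theta)$ is negligible.

Let $\chi$ be a smooth function of $(t-t_*)/s$ that equals $0$ for $t-t_*\leq-s/4$ and $1$ for $t-t_*\geq s/4$. Define
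$$
(\phi'',\Theta'')=(1-\chi)(\phi',\Theta')+\chi(\phi,\Theta),\qquad g''=(\dd\phi'')^2+h''_{ij}\,\dd\Theta''^i\dd\Theta''^j,
$$
where $h''$ is the inverse of the matrix $\langle\dd\Theta''^i,\dd\Theta''^j\rangle_g$. Applied to $(\phi,\Theta)$ or $(\phi',\Theta')$, this formula returns $g$. Hence $g''=g$ for $|t-t_*|\geq s/4$, and $g''-g$ is $O(q^{C-K/3})$ in $C^l$. The curves $\Theta''=\theta$ are geodesics of $g''$. Finally put $g_1=g+\chi_1(g''-g)$, where $\chi_1$ is a smooth function of $(x-x_*)/s$ that equals one for $|x-x_*|\leq s/4$ and vanishes for $|x-x_*|\geq s/2$. If $K$ is large enough, $g_1\to g$ in $C^l$ as $q\to\infty$.

The curves $\Theta''=\theta$ have slope $O(r)$, so for $\theta$ close to $\theta^0$ they stay in the region where $\chi_1=1$. Each of them joins the returning geodesic with label $\theta$ to the outgoing geodesic with the same label. All these geodesics of $g_1$ are therefore closed. The required chart is $(\phi,\Theta)$, centred at the point of the curve $\Theta=\theta^0$ with $t=t_*+3s/4$.
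\end{proof}

\noindent{\bf Proof of Proposition \ref{flat}:}\\
We may start from a metric $g$ as in Lemma \ref{tube}. Since $F$ is symplectic and fixes the points $(y,0)$,
$$
\dd F(y,0)=\begin{pmatrix}I&B(y)\\0&I\end{pmatrix}
$$
with $B(y)$ symmetric. In the chart we use $t$ as time. The geodesics of a metric $(1-2U)g$ are then the trajectories of the Hamiltonian
\begin{equation}\label{ham}
1-\sqrt{1-2U-h^{ij}\eta_i\eta_j}=U+\tfrac12h^{ij}\eta_i\eta_j+O\big((|U|+|\eta|^2)^2\big).
\end{equation}
Fix $\beta\in C_0^\infty(\ell/2,\ell)$ with $\int\beta=1$, and a cut-off $\chi(y)$ equal to one near $y=0$. Adding $s\beta(t)\chi(y)\delta^{ij}$ to $h^{ij}$ preserves the conclusions of Lemma \ref{tube}, and by (\ref{ham}) it adds $sI$ to $B(0)$. So we may assume that $B(0)$ is invertible. After a linear change of $y$, we have $B(0)=\mathrm{diag}(s_1,\dots,s_n)$ with $s_i=\pm1$.

Now consider the metrics
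$$
\big(1-2\epsilon^2\beta(t)\chi(y)v(y)\big)g,\qquad v(y)=\sum_{1\leq|\alpha|\leq m}v_\alpha y^{2\alpha}.
$$
They all have $\gamma$ as a closed geodesic. Write the Poincar\'e map in the variables $(y,\zeta)$, where $\eta=\epsilon\zeta$, and call it $F_{\epsilon,v}$. Because $F(y,0)=(y,0)$, this family of symplectic germs extends smoothly to $\epsilon=0$, and $F_{\epsilon,v}=\Id+\epsilon X+O(\epsilon^2)$. The vector field $X$ is Hamiltonian. Its $y$-component is $B(y)\zeta$, and by (\ref{ham}) its $\zeta$-component at $\zeta=0$ is $-\nabla v$. Its Hamiltonian is therefore
$$
H_v=\tfrac12\langle B(y)\zeta,\zeta\rangle+v(y).
$$
The $(2m-1)$-jets of symplectic germs fixing the origin form a Lie group. Taking the logarithm in this group, we see that the jet of $F_{\epsilon,v}$ is the time-$\epsilon$ map of a polynomial Hamiltonian $H_{\epsilon,v}$ with terms of degrees $2$ to $2m$. It depends smoothly on $(\epsilon,v)$, and $H_{0,v}$ is the Taylor polynomial of $H_v$.

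Write the quadratic part of $v$ as $\frac12\sum s_ia_i^2y_i^2$, with the $a_i$ near fixed, rationally independent, positive numbers. The quadratic part of $H_v$ is then $\sum s_ia_iI_i$, where $I_i=\frac12(a_iy_i^2+\zeta_i^2/a_i)$. So for small $\epsilon$ the Hamiltonian $H_{\epsilon,v}$ has a Birkhoff normal form
$$
\sum_{1\leq|\alpha|\leq m}b_\alpha(\epsilon,v)I^\alpha,
$$
whose coefficients are smooth in $(\epsilon,v)$. At $\epsilon=0$ the coefficients with $|\alpha|=1$ are the numbers $s_ia_i$. For $|\alpha|\geq2$, averaging $y^{2\alpha}$ over the angles gives
$$
b_\alpha(0,v)=v_\alpha\prod_i\binom{2\alpha_i}{\alpha_i}(2a_i)^{-\alpha_i}+\big(\text{a function of the }v_{\alpha'}\text{ with }|\alpha'|<|\alpha|\big).
$$
This system is triangular. Hence there is $v^0$ with $b_\alpha(0,v^0)=0$ for all $|\alpha|\geq2$, and $\partial b/\partial v$ is invertible at $(0,v^0)$. By the implicit function theorem, for every small $\epsilon$ and every $b'\in\R^n$ near $(s_ia_i)_i$ there is $v$ near $v^0$ for which the normal form is exactly $\sum b_i'I_i$.

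Choose $b'$ with $\epsilon b'\in2\pi\mathbb Q^n$. The $(2m-1)$-jet of the Poincar\'e map is then conjugate to a rotation of some finite order $p$, and its $p$-th iterate is $\Id+O(|z|^{2m})$. The coefficients of $v$ stay bounded, so these metrics tend to $g$ in $C^\infty$ as $\epsilon\to0$.\qed\\

From now until the end of the proof of Proposition \ref{island}, let $d=2$. On $0\leq t\leq\ell/2$, the linearised trajectory with initial data $w=(y,\eta)$ has position
$$
\mathcal J(t,w)=y+\eta\int_0^t h(t',0)^{-1}\,\dd t' .
$$
For $w\neq0$ its zeros are simple. Let $L$ be the linearised Poincar\'e map of the metric just constructed, and let $p$ be its order. We can arrange that
\begin{equation}\label{cover}
\text{for each }w\neq0\text{ there are }0\leq j<p\text{ and }0<t<\ell/2\text{ with }\mathcal J(t,L^jw)=0 .
\end{equation}
Indeed, the lines $\R w$ for which $\mathcal J(\cdot,w)$ vanishes in $(0,\ell/2)$ form a non-empty open arc of the projective line, independent of $\epsilon$ and $v$. Fix $\epsilon$. If $\epsilon b'/2\pi$ is irrational, finitely many preimages of this arc under powers of $L$ cover the projective line. This remains true when $b'$ is moved slightly so as to make $\epsilon b'/2\pi$ rational.

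Fix $l$, and let $g$ be such a metric, with Poincar\'e map $F$ satisfying (\ref{cover}) and
\begin{equation}\label{Fp}
F^p=\Id+O(|z|^{l+2}).
\end{equation}
By compactness there is a non-negative $\vartheta\in C_0^\infty(0,\ell/2)$ such that the point $t$ in (\ref{cover}) can always be chosen with $\vartheta(t)>0$. Let $\mathcal V$ be the space of smooth functions $V(t,x)$ supported in a fixed, smoothly bounded, compact region of the strip $0<t<\ell/2$. We take this region to contain $\operatorname{supp}\vartheta\times[-R,R]$ in its interior, with $R$ large. For small $\rho>0$ and $V\in\mathcal V$ put
$$
g_{\rho,V}=\big(1-2\rho^2V(t,y/\rho)\big)g .
$$
By (\ref{ham}), in the variables $(x,\xi)=(y,\eta)/\rho$ its geodesics cross the strip as trajectories of
$$
H=\frac{2V+h(t,\rho x)^{-1}\xi^2}{1+\sqrt{1-\rho^2\big(2V+h(t,\rho x)^{-1}\xi^2\big)}} .
$$
The rest of the way, from $t=\ell/2$ back to $t=0$, is described by a map $F^{\mathrm{out}}_\rho(z)=\rho^{-1}F^{\mathrm{out}}(\rho z)$ that does not depend on $V$. Both formulae extend smoothly through $\rho=0$. We obtain Poincar\'e maps $F_{\rho,V}$ for all $(\rho,V)$ near $(0,0)$, with $F_{0,0}=L$.

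The map $F_{\rho,V}^p:(x,\xi)\mapsto(x',\xi')$ is close to the identity. So each $w$ with $|w|\leq2$ determines one trajectory of $p$ turns with $(x,\xi')=w$. Let $x_j(t,w)$, $0\leq j<p$, be its positions during the successive passages through the strip. At $(\rho,V)=(0,0)$ we have $x_j(t,w)=\mathcal J(t,L^jw)$. Define
$$
G_{\rho,V}(w)=\xi'(x'-x)-\mathcal A ,
$$
where $\mathcal A$ is the action of the trajectory. That is, each passage contributes $\int\xi\,\dd x-H\,\dd t$, and each application of $F^{\mathrm{out}}_\rho$ contributes the primitive of $(F_\rho^{\mathrm{out}})^*(\xi\,\dd x)-\xi\,\dd x$ that vanishes at the origin. The first variation formula shows that $G_{\rho,V}$ generates $F_{\rho,V}^p$, and that
\begin{equation}\label{radon}
(\partial_VG_{\rho,V})u\,(w)=\sum_{j=0}^{p-1}\int a_j(t,w)\,u\big(t,x_j(t,w)\big)\,\dd t .
\end{equation}
Here $a_j$ is the value of $\partial H/\partial V$ along the $j$-th passage, so $a_j=1$ when $\rho=0$. Moreover $G_{\rho,0}(0)=0$, and so (\ref{Fp}) gives
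\begin{equation}\label{small}
G_{\rho,0}=O(\rho^{l+1})\quad\text{in }C^\infty .
\end{equation}

We use the language of smooth tame maps from \cite[Part II]{Ham}. Products, compositions, integrals over a variable, inverses of diffeomorphisms and flows of vector fields are smooth tame operations. In particular $x_j$, $a_j$ and $G_{\rho,V}$ are smooth tame functions of $(\rho,V)$.

\begin{lem}\label{inverse}
There is a closed disc $D\subset\{|w|<2\}$ such that, for $(\rho,V)$ near $(0,0)$, the operators $\partial_VG_{\rho,V}:\mathcal V\to C^\infty(D)$ have a smooth tame family of right inverses.
\end{lem}

\begin{proof}
Choose a closed disc $D_0$ about a point $w_*$ with $|w_*|=1$, so small that the sets $L^jD_0$, $0\leq j<p$, are disjoint. For $\psi\in C_0^\infty(D_0)$ define the back projection
$$
\Pi\psi(t,x)=\vartheta(t)\sum_j\int\delta\big(x-x_j(t,w')\big)\psi(w')\,\dd w' .
$$
For each $t$ and $j$, position and momentum at time $t$ can be used as coordinates in place of $w'$. In these coordinates the integral is an ordinary integral over the momentum. Hence $\Pi\psi\in\mathcal V$, and $\Pi$ is smooth tame. By (\ref{radon}), the operator $A=(\partial_VG_{\rho,V})\Pi$ has on $D_0\times D_0$ the kernel
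$$
\sum_{i,j}\int\vartheta(t)\,a_i(t,w)\,\delta\big(x_i(t,w)-x_j(t,w')\big)\,\dd t .
$$

If $i\neq j$, the argument of $\delta$ is $C^1$-close to $\mathcal J(t,L^iw-L^jw')$, and $L^iw\neq L^jw'$. Its zeros in $t$ are therefore simple. These terms add up to a smooth kernel $\Gamma_1(w,w')$. If $i=j$, write $w'=w+se$ with $s\in\R$ and $e\in S^1$. Then
$$
x_j(t,w')-x_j(t,w)=s\,U_j(t,w,e,s),
$$
where $U_j$ is smooth and $C^1$-close to $\mathcal J(t,L^je)$. The factor $|s|^{-1}$ in $\delta(sU_j)$ cancels the Jacobian of polar coordinates, and we obtain
\begin{equation}\label{form}
A\psi(w)=\int_{S^1}\int_\R\Gamma(w,e,s)\,\psi(w+se)\,\dd s\,\dd e+\int\Gamma_1(w,w')\,\psi(w')\,\dd w' ,
\end{equation}
with $\Gamma=\frac12\sum_j\int\vartheta\,a_j\,\delta(U_j)\,\dd t$. Since all zeros are simple, $\Gamma$ and $\Gamma_1$ are smooth, and they are smooth tame functions of $(\rho,V)$. At $(\rho,V)=(0,0)$, the function $\Gamma$ is strictly positive by (\ref{cover}) and the choice of $\vartheta$.

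Consider any operator of the form (\ref{form}) with compactly supported $\Gamma$ and $\Gamma_1$. The first term has the full symbol $\iint\Gamma(w,e,s)e^{ise\cdot\zeta}\,\dd s\,\dd e$. Integrating in $s$, and then using $e\cdot\zeta$ as the variable on the circle, shows that this is a classical symbol of order $-1$, with principal part
$$
2\pi|\zeta|^{-1}\sum_\pm\Gamma\big(w,\pm\zeta^\perp/|\zeta|,0\big).
$$
The norm of the operator from $L^2$ to $H^1$ is bounded by a fixed number of derivatives of $\Gamma$ and $\Gamma_1$. Its commutator with $\partial_w$ has the same form, with kernels $\partial_w\Gamma$ and $(\partial_w+\partial_{w'})\Gamma_1$.

Regard $D_0$ as a subset of a flat torus with Laplacian $\Delta_0$, and write $\|\cdot\|_s$ for the Sobolev norms there. At $(\rho,V)=(0,0)$, G\aa rding's inequality gives
$$
\operatorname{Re}\langle A\psi,\psi\rangle\geq c\|\psi\|_{-1/2}^2-C\|\psi\|_{-1}^2
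$$
for $\psi$ supported in a fixed neighbourhood of $w_*$. If this neighbourhood is small enough, the last term can be absorbed. This follows from the compactness of $H^{-1/2}\subset H^{-1}$, because no non-zero element of $H^{-1/2}$ is supported at a point. Let $\chi$ be a real cut-off supported in such a neighbourhood and equal to one near a closed disc $D$. Put
$$
\tilde A=\chi A\chi+(1-\chi)(1+\Delta_0)^{-1/2}(1-\chi).
$$
At $(\rho,V)=(0,0)$ this operator is elliptic of order $-1$, and $\operatorname{Re}\langle\tilde A\psi,\psi\rangle\geq c\|\psi\|^2_{-1/2}$. It is thus an isomorphism $L^2\to H^1$. There is an integer $a$ such that the same holds, uniformly, whenever $|\rho|$ and $\|V\|_{C^a}$ are small.

By ellipticity, $\tilde A$ is then bijective on smooth functions. Commuting it with derivatives, and increasing $a$ if necessary, we get for integers $s\geq1$
$$
\|\psi\|_s\leq C_s\Big(\|\tilde A\psi\|_{s+1}+\sum_{j=1}^s\big(1+\|V\|_{C^{a+j}}\big)\|\psi\|_{s-j}\Big).
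$$
Interpolation and Young's inequality turn this into the tame estimate
$$
\|\psi\|_s\leq C_s\Big(\|\tilde A\psi\|_{s+1}+\big(1+\|V\|_{C^{a+s}}\big)\|\tilde A\psi\|_1\Big).
$$
The family $\tilde A^{-1}$ is continuous by the resolvent identity. A continuous tame family of inverses of a smooth tame family is smooth tame \cite[Theorem II.3.1.1]{Ham}.

Let $\mathrm{Ext}$ be a tame linear extension operator from $D$ to the torus. On $D$ we have $\tilde A\psi=A\chi\psi$. Hence $f\mapsto\Pi\chi\tilde A^{-1}\mathrm{Ext}f$ is the required right inverse.
\end{proof}

\noindent{\bf Proof of Proposition \ref{island}:}\\
Choose $g_0\in\U$ and $l$ such that $\U$ contains a $C^l$-ball about $g_0$. By the preceding constructions, this ball contains a metric $g$ satisfying (\ref{cover}) and (\ref{Fp}). Define a map from a neighbourhood of the origin in $\R\times\mathcal V$ to $\R\times C^\infty(D)$ by
$$
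\Psi(\rho,W)=\Big(\rho,\ \rho^{-l}\big(G_{\rho,\rho^lW}-G_{\rho,0}\big)\Big)=\Big(\rho,\ \int_0^1(\partial_VG_{\rho,s\rho^lW})W\,\dd s\Big).
$$
The second expression shows that $\Psi$ is smooth tame, also at $\rho=0$, and that $\Psi(0,0)=(0,0)$. Its derivative is block triangular, with diagonal entries $1$ and $\partial_VG_{\rho,\rho^lW}$. By Lemma \ref{inverse}, the derivative has a smooth tame family of right inverses.

The Nash--Moser theorem \cite[Theorem III.1.1.3]{Ham} states that a smooth tame map between tame Fr\'echet spaces with this property is locally surjective. So the image of the set where $\|W\|_{C^l}<1$ contains a neighbourhood of $(0,0)$. By (\ref{small}), $\rho^{-l}G_{\rho,0}\to0$ in $C^\infty(D)$. Hence, for each small $\rho>0$, the point $(\rho,\rho^{-l}(f-G_{\rho,0}))$ lies in this image for all $f$ in some neighbourhood of zero. This gives $W$ with $\|W\|_{C^l}<1$ and
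$$
G_{\rho,\rho^lW}=f\quad\text{on }D .
$$
The corresponding metric is $(1-2\rho^{l+2}W(t,y/\rho))g$. Its $C^l$-distance from $g$ is $O(\rho^2)$, so it belongs to $\U$ if $\rho$ is small. The return time is close to $p$ times the length of $\gamma$.\qed\\

\noindent{\bf Proof of Proposition \ref{cluster}:}\\
Choose coordinates in which the volume element is $\dd x$ and the given unit covector is $(0,\xi_0)$. For a flat orbit put $r=\lambda^{-2/m}$. For a periodic island let $r$ be a small constant. In both cases $\lambda r^2\geq\lambda^{1/2}$ for large $\lambda$.

Near $(0,\xi_0)$ the map $\Phi_T$ has a homogeneous generating function $S$, so that $\Phi_T(\partial_\xi S,\xi)=(x,\partial_xS)$. The operator $e^{-iT\sqrt\Delta}$ is a Fourier integral operator associated with $\Phi_T$. Since the subprincipal symbol of $\sqrt\Delta$ vanishes, its principal symbol is the canonical half-density times a Maslov factor \cite{DG}. Microlocally near this point we therefore have
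$$
e^{-iT\sqrt\Delta}u(x)=(2\pi)^{-d}\int e^{iS(x,\xi)}b(x,\xi)\hat u(\xi)\,\dd\xi,\qquad b=e^{i\beta}|\det\partial_x\partial_\xi S|^{1/2}+O(|\xi|^{-1}),
$$
with a real constant $\beta$.

Suppose that $|x|\leq dr$ and $|\xi-\lambda\xi_0|\leq2\lambda r$. For a flat orbit, $\partial_\xi S-x=O(r^m)$ and $\partial_x\partial_\xi S-I=O(r^{m-1})$. Euler's identity then gives $S-x\cdot\xi=O(\lambda r^m)=O(\lambda^{-1})$. For a periodic island, $S=x\cdot\xi$. In both cases
\begin{equation}\label{near}
e^{iS(x,\xi)}b(x,\xi)=e^{ix\cdot\xi}\big(e^{i\beta}+O(\lambda^{-1})\big).
\end{equation}

Fix $\psi\in C_0^\infty((-\frac12,\frac12)^d)$ with $\|\psi\|_{L^2}=1$, and put
$$
u_\nu(x)=r^{-d/2}\psi(x/r)e^{i\nu\cdot x},\qquad \nu\in2\pi r^{-1}\Z^d,\quad|\nu-\lambda\xi_0|\leq\lambda r .
$$
There are at least $c(\lambda r^2)^d$ of these unit vectors. Each $\hat u_\nu$ has $L^1$ norm $O(r^{-d/2})$, and the part outside $|\xi-\lambda\xi_0|\leq2\lambda r$ is $O(\lambda^{-\infty})$. So (\ref{near}) gives $\langle e^{-iT\sqrt\Delta}u_\nu,u_\nu\rangle=e^{i\beta}+O(\lambda^{-1})$, and hence
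$$
\sum_j\big(1-\cos(T\lambda_j+\beta)\big)|\langle u_\nu,\varphi_j\rangle|^2=O(\lambda^{-1}).
$$
A direct computation also gives $\|(\Delta-\lambda^2)u_\nu\|\leq Cr\lambda^2$. Let $\Lambda$ be the set of $j$ with
$$
\lambda/2\leq\lambda_j\leq2\lambda\qquad\text{and}\qquad\operatorname{dist}(T\lambda_j+\beta,2\pi\Z)\leq\lambda^{-1/3}.
$$
The last two estimates show that $\sum_{j\in\Lambda}|\langle u_\nu,\varphi_j\rangle|^2\geq\frac12$ if $r$ is small and $\lambda$ is large. On the other hand, Parseval's identity on the cube of side $r$ gives $\sum_\nu|\langle u_\nu,\varphi_j\rangle|^2\leq\|\psi\|_\infty^2$ for each $j$. Summing over $\nu$ and $j$, we find $\#\Lambda\geq c(\lambda r^2)^d$.

The $\lambda_j$ with $j\in\Lambda$ lie within $T^{-1}\lambda^{-1/3}$ of a set of $O(\lambda)$ points of $[\lambda/3,3\lambda]$. One of these points $\mu$ therefore satisfies $Z(\mu)\geq c\lambda^{d-1}r^{2d}$. This gives both assertions.\qed

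\end{document}
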